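# Convergence of the immersed boundary method for an elastic curve moving in a two-dimensional Navier–Stokes fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Peskin's immersed boundary method converges for a closed elastic curve moving in a two-dimensional periodic Navier–Stokes or Stokes fluid, for as long as the exact solution is piecewise smooth. The scheme is the standard fully discrete one, with explicit elastic force and a discrete delta function of width proportional to the mesh size $h$. The error in the position of the curve is $O(h)$ in $L^2_tL^2_s$, and the velocity error is $O(h^{1-\delta})$ in $L^2_tL^2_x$ for every $\delta>0$.

## 1. Introduction

The immersed boundary (IB) method [11] has been used for fluid–structure interaction since 1972. Its convergence for the basic problem, a thin elastic boundary moving with the fluid, has remained open. Milewski and Peskin [9] wrote in 2025 that "numerical convergence to the fully coupled equations is still unproved".

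**Previous results.**

* Mori [10] proved error estimates for stationary Stokes flow with a prescribed curve and force, and convergence for a simple small-amplitude dynamic model. Liu and Mori [7, 8] and Saito and Sugitani [12] extended the stationary theory.
* Tong [14] treated the moving Hookean string in Stokes flow with a mollified delta function but no grid. He proved convergence as the mollification vanishes, either assuming uniform bounds on the approximate solutions or adding a Fourier projection to the equations.
* Milewski and Peskin [9] proved convergence of the fully discrete Navier–Stokes scheme for one particle, with a delta function whose width stays fixed as $h\to0$.
* Fernández, Li and Olshanskii [5] proved convergence of a different unfitted method, a semidiscrete CutFEM for a thick solid. Their proof uses elements of degree at least three to obtain Lipschitz control of the interface.

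**What is new.** Theorem 1 proves convergence, with rates, of the fully discrete IB method for the nonlinear moving-boundary problem in two dimensions. It assumes no smallness of the motion and no a priori bound on the numerical solution. The scheme is not filtered or otherwise modified. As usual in error analysis, regularity of the exact solution is assumed; see [15] for well-posedness in the plane. Three dimensions are not treated.

**Method.** Ambrose, Siegel and Zhang [2] proved convergence of a boundary integral method for Stokes flow. Their key idea is to let the parabolic smoothing of the leading interface operator absorb lower-order errors, with a smooth Fourier filter controlling the commutators, inside a continuation argument. We carry this idea over to the IB method. There are two obstacles.

First, the exact velocity has a kink on the curve, so interpolation from the grid makes an $O(1)$ error in its tangential derivative. We remove the kink from a thin layer whose width adapts to the numerical error $e$.

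Second, the resulting energy estimate contains the *first* power of $\|e\|_{L^2}$ and does not close. Parabolic smoothing closes it, by bounding the low frequencies of $e$ by the *square* of the energy norm. The filter acts only on test functions.

We also use the relative energy method [3] and a maximal function argument as in [1]. Fischer and Hensel [6] used a related correction of a velocity kink to prove weak–strong uniqueness for two-phase flow.

## 2. The theorem

### The continuous problem

Let $\mathbb S=\mathbb R/2\pi\mathbb Z$ and $\Omega=\mathbb S\times\mathbb S$. The viscosity is scaled to 1 and the density $\varrho\ge0$ is fixed; $\varrho=0$ is Stokes flow. The equations are

$$
\begin{gathered}
\varrho\,(v_t+\operatorname{div}(v\otimes v))-\Delta v+\nabla q=g+\int_{\mathbb S}F\,\delta(x-Y(s,t))\,ds,\\
\operatorname{div}v=0,\qquad Y_t=v(Y,t),\qquad F=\partial_s\mathcal T(Y_s).
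\end{gathered}\tag{1}
$$

The body force $g$ has mean zero and may vanish. The mean of $v$ is constant in time, which is automatic if $\varrho>0$. We assume:

**(S)** $Y\in C^\infty(\mathbb S\times[0,T];\mathbb R^2)$, and each $Y(\cdot,t)$ embeds $\mathbb S$ as a curve $\Gamma(t)\subset\Omega$. The velocity $v$ is continuous. The functions $v,q,g$ are smooth in $(x,t)$ up to the curve from either side.

**(W)** Let $\mathcal Q$ be the range of $Y_s$. There is an energy density $W:\mathbb R^2\to\mathbb R$, smooth near $\mathcal Q$ with $\mathcal T=\nabla W$ there. With $W(P|Q)=W(P)-W(Q)-\mathcal T(Q)\cdot(P-Q)$, we have for all $P,P'\in\mathbb R^2$ and $Q\in\mathcal Q$

$$
|\mathcal T(P)|\le C(1+|P|),\qquad W(P'|P)\le C|P'-P|^2,\qquad W(P|Q)\ge c|P-Q|^2,\quad c>0 .
$$

Condition (W) holds for the Hookean law $W=\frac\kappa2|P|^2$. It also holds for springs with a rest length, $W=\frac\kappa2(|P|-\ell_0)^2$ with $\mathcal T(0)=0$, when the exact string is under tension, that is, $|Y_s|>\ell_0$. Indeed, $W(P|Q)\ge\frac\kappa2(1-\ell_0/|Q|)|P-Q|^2$.

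By (W), the matrix $\mathbb A=W''(Y_s)$ is positive definite, and for $Q\in\mathcal Q$ and all $P$,

$$
|\mathcal T(P)-\mathcal T(Q)|\le C|P-Q|,\qquad |\mathcal T(P)-\mathcal T(Q)-W''(Q)(P-Q)|\le C|P-Q|^2. \tag{2}
$$

### The scheme

Let $2\pi/h$ be an integer, and let $\hat x_1,\hat x_2$ be the coordinate vectors. Take $\ell=h/2$ for the staggered (MAC) grid, or $\ell=h$ for the collocated grid. Pressures live on $h\mathbb Z^2$, and the velocity component $u_i$ lives on $\Omega_i=h\mathbb Z^2+\ell\hat x_i$, both modulo $2\pi$. Write $(\cdot,\cdot)_h$ and $\|\cdot\|_h$ for the $\ell^2$ product and norm with weight $h^2$.

Let $D=(D_1,D_2)$ and $D^-_j$ be forward and backward difference quotients. Set

$$
\Delta_h=\sum_jD_j^-D_j,\qquad \operatorname{div}_hu=\sum_i\frac{u_i(\cdot+\ell\hat x_i)-u_i(\cdot-\ell\hat x_i)}{2\ell},\qquad \nabla_h=-\operatorname{div}_h^* .
$$

The convection term is $\mathcal C_h(u)_i=\sum_jD_j^-\mathcal B_{ij}(u,u)$. Here $\mathcal B_{ij}(u,u')(x)$ is a fixed finite linear combination of products $u_i(x+hy)\,u'_j(x+hy')$, with coefficients adding to 1. This covers the conservative MAC formula. For discretely divergence-free fields it also covers the centred advective, conservative and skew-symmetric formulas on the collocated grid.

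Let $\delta_h(x)=h^{-2}\vartheta(x_1/h)\vartheta(x_2/h)$, where $\vartheta$ is Lipschitz, compactly supported, and satisfies

$$
\sum_{k\in\mathbb Z}\vartheta(r-k)=1,\qquad \sum_{k\in\mathbb Z}(r-k)\vartheta(r-k)=0 .
$$

Peskin's four-point function and the centred B-splines of degree at least one qualify. Interpolation is defined by $(Ju)_i(y)=h^2\sum_{x\in\Omega_i}u_i(x)\delta_h(x-y)$. It reproduces affine functions.

Let $t_n=n\tau\le T$ and $\bar\partial f^n=(f^n-f^{n-1})/\tau$. The markers $X^n_m$ have equally spaced labels $s_m=m\Delta s\in\mathbb S$, and $X^n(s)$ is their piecewise linear interpolant. The scheme is

$$
\begin{gathered}
f_m^{n-1}=\frac1{\Delta s}\Big[\mathcal T\Big(\frac{X^{n-1}_{m+1}-X^{n-1}_m}{\Delta s}\Big)-\mathcal T\Big(\frac{X^{n-1}_m-X^{n-1}_{m-1}}{\Delta s}\Big)\Big],\\
\varrho\big(\bar\partial u^n+\mathcal C_h(u^{n-1})\big)-\Delta_hu^n+\nabla_hp^n=g_h^n+\sum_mf_m^{n-1}\delta_h(\cdot-X_m^{n-1})\,\Delta s,\\
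\operatorname{div}_hu^n=0,\qquad \bar\partial X_m^n=(Ju^n)(X_m^{n-1}).
\end{gathered}\tag{3}
$$

Here $g_h^n$ is $g(t_n)$ sampled on the grid, minus its grid mean; either one-sided value may be used on the curve. We take $X_m^0=Y(s_m,0)$ and $\operatorname{div}_hu^0=0$. Every $u^n$ is required to have the same mean as $v$; when $\varrho>0$ this restricts only $u^0$. Each step is a linear Stokes problem that determines $u^n$ uniquely.

Write $Y^n=Y(\cdot,t_n)$, and similarly for the other exact quantities. Put $e^n=X^n-Y^n$.

**Theorem 1.** *Assume (S) and (W), and fix $A\ge1$. There are $c_*,h_0,C>0$ with the following property. If*

$$h\le h_0,\qquad \Delta s\le Ah,\qquad \tau\le c_*h,\qquad \|u^0-v^0\|_h\le Ah,$$

*then*

$$
\max_n\Big(\|e^n\|_{H^1}+\varrho^{1/2}\|u^n-v^n\|_h\Big)+\Big(\tau\sum_n\|D(u^n-v^n)\|_h^2\Big)^{1/2}\le Ch^{1/2}, \tag{a}
$$

$$
\Big(\tau\sum_n\|e^n\|_{L^2}^2\Big)^{1/2}\le Ch . \tag{b}
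$$

*Moreover, for every $\delta>0$,*

$$
\max_n\|e^n\|_{L^2}+\Big(\tau\sum_n\|u^n-v^n\|_h^2\Big)^{1/2}\le C_\delta h^{1-\delta},\qquad \max_n\|e^n\|_{L^\infty}\le C_\delta h^{3/4-\delta}. \tag{c}
$$

**Notation.** Put $\varepsilon=h^{1/2}$. On $\mathbb S$, the $L^2$ product is $\langle\cdot,\cdot\rangle$, and $|\psi|_\alpha=\|\Lambda^\alpha\psi\|_{L^2}$ with $\Lambda=(1-\partial_s^2)^{1/2}$. On $\Omega$, the $L^2$ product is $(\cdot,\cdot)$, and $\|\varphi\|_\alpha=\|(-\Delta)^{\alpha/2}\varphi\|_{L^2}$ for mean-zero $\varphi$. Fix a smooth even function $\chi$, equal to 1 on $[-1,1]$ and supported in $[-2,2]$.

## 3. Grid operators

Let $K_1$ be the hat function $h^{-2}\prod_j(1-|x_j|/h)_+$ averaged over translations by $[-\ell,\ell]\hat x_2$. Define $K_2$ in the same way with $\hat x_1$. Set

$$
(\Pi\varphi)_i=(K_i*\varphi_i)|_{\Omega_i},\qquad (Iw)_i=h^2\sum_{x\in\Omega_i}w_i(x)K_i(\cdot-x).
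$$

Then $(w,\Pi\varphi)_h=(Iw,\varphi)$. Both operators preserve means, reproduce affine functions, and are bounded between $L^p$ and the grid spaces $\ell^p$. Also, $\operatorname{div}_h\Pi\varphi$ is a local average of $\operatorname{div}\varphi$, so $\Pi$ preserves incompressibility.

Each $K_i$ has a box function of width $h$ as a convolution factor in each direction. Summation by parts therefore gives

$$
(G,\partial_j(Iw)_i)=(M_{ij}G,D_jw_i)_h . \tag{4}
$$

Here $M_{ij}G(x)$ is the average of $G$ against a probability density of size $O(h^{-2})$ supported in $B(x,Ch)$. We apply $M$ to matrices entrywise. For a scalar grid function $p$,

$$
(p,\operatorname{div}_hw)_h=\sum_i(p_i^\sharp,D_iw_i)_h, \tag{5}
$$

where $p_i^\sharp(x)$ is an average of one or two values of $p$ within distance $h$ of $x$.

Let $\omega(y,R)^2=h^2\sum_{|x-y|\le R}|Dw(x)|^2$. Since $I$ and $J$ are local and reproduce constants,

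$$
|Jw-Iw|(y)+h|\nabla Jw(y)|+h|\nabla Iw(y)|\le C\,\omega(y,Ch). \tag{6}
$$

For mean-zero $w$ we use the standard discrete Poincaré, Ladyzhenskaya and Sobolev inequalities

$$
\|w\|_h\le C\|Dw\|_h,\quad \|w\|_{\ell^4}^2\le C\|w\|_h\|Dw\|_h,\quad \|w\|_\infty\le C|\log h|^{1/2}\|Dw\|_h . \tag{7}
$$

If also $\operatorname{div}_hw=0$, let $\tilde w$ be the Leray projection of $Iw$. Then

$$
\|\tilde w\|_1\le C\|Dw\|_h,\quad \|Iw-\tilde w\|_0\le Ch\|Dw\|_h,\quad |(Iw-\tilde w)\circ Y|_0\le C\varepsilon\|Dw\|_h . \tag{8}
$$

The first bound follows from (6). For the second, take $G\in H^1$ and let $p$ consist of its cell averages. By (4) and (5),

$$(Iw,\nabla G)=-\sum_i(M_{ii}G-p_i^\sharp,D_iw_i)_h.$$

Poincaré's inequality bounds this by $Ch\|\nabla G\|_{L^2}\|Dw\|_h$. The third bound follows from the first two and the trace inequality $\|f\|_{L^2(\Gamma)}^2\le C\|f\|_{L^2}\|f\|_{H^1}$.

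## 4. Moving the kink away from the markers

### The induction hypothesis

Let $d_n$ and $\mathcal E^n$ be the dissipation and relative energy defined in (13) below; $\mathcal E^n$ controls $|e_s^n|_0^2$. Let $C_*\ge1$ be a constant to be chosen. In Sections 4–6 we assume

$$
\mathcal E^k\le C_*h,\qquad \|e^k\|_\infty\le h^{2/3}\qquad(0\le k<n_*), \tag{H}
$$

and prove estimates for $n\le n_*$. We allow $h$ and $\tau/h$ to be small depending on $C_*$. **The constants in $\lesssim$ do not depend on $C_*$ or $n_*$.**

### The layer

Put $e^{-1}=e^0$. Let $\rho_\varepsilon\ge0$ be a standard mollifier supported in $[-\varepsilon,\varepsilon]$. With a large constant $C_0$, fixed in Lemma 3, define

$$
\sigma^n(s)=C_0h+\int\rho_\varepsilon(s-s')\max_{|s''-s'|\le3\varepsilon}|e^{n-1}(s'')|\,ds' .
$$

The definition and (H) give

$$
\begin{gathered}
C_0h+\max_{|s'-s|\le2\varepsilon}|e^{n-1}(s')|\le\sigma^n(s)\lesssim h^{2/3},\qquad |\sigma^n_s|+\varepsilon|\sigma^n_{ss}|\lesssim1,\\
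|\bar\partial\sigma^n|+\varepsilon|\bar\partial\sigma^n_s|\lesssim\|\bar\partial e^{n-1}\|_\infty,\qquad
|\sigma^n|_0\lesssim h+|e^{n-1}|_0+\varepsilon|e_s^{n-1}|_0 .
\end{gathered}\tag{9}
$$

The last bound uses $\max_U|e|^2\lesssim\varepsilon^{-1}\int_U|e|^2+\varepsilon\int_U|e_s|^2$ on intervals $U$ of length $6\varepsilon$. For $n\ge1$ set

$$
\mu_n=|\sigma^n|_0+|\sigma^{n-1}|_0+\mathcal E^{n-1},\qquad\text{so that}\quad h\lesssim\mu_n\lesssim h^{2/3}.
$$

Near $\Gamma(t)$ use the smooth coordinates $x=Y(s,t)+r\,\mathbf n(s,t)$, where $\mathbf n$ is a unit normal. Let $\Sigma_n$ be the $Ch$-neighbourhood of the union of the strips $\{|r|\le2\sigma^k(s)\}$ at times $t_k$, for $k=n-1,n$. Here $C$ is large enough to cover all stencils. Its indicator on the grid satisfies $\|1_{\Sigma_n}\|_h^2\lesssim\mu_n$.

For a scalar function $b(s)$ define, in the coordinates at time $t_n$,

$$
Z^nb=\nabla^\perp\Big(\tfrac12\,b(s)\,r_+^2\,\chi\big(r/\sigma^n(s)\big)\Big).
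$$

This field is Lipschitz, divergence-free and of mean zero, and it vanishes on $\Gamma(t_n)$.

**Lemma 2.** *Suppose $\varepsilon^k|\partial_t^i\partial_s^kb(s,t)|\le\beta$ for $i\le1$ and $k\le2$. Then $z^n=Z^nb(\cdot,t_n)$ satisfies*

$$
\|z^n\|_{W^{1,\infty}}\lesssim\beta,\qquad \|z^n\|_{L^2}\lesssim\beta h,\qquad
\|\bar\partial z^n\|_{L^p}\lesssim\beta\mu_n^{1/p}\big(1+\|\bar\partial e^{n-1}\|_\infty\big)\quad(p=1,2).
$$

*Proof.* The derivatives of order $k\le2$ of $r_+^2\chi(r/\sigma)$ in $(r,\sigma)$ are $O(\sigma^{2-k})$. By (9) and $\sigma^n\le\varepsilon$, we get $|z^n|\lesssim\beta\sigma^n$ and $|\nabla z^n|\lesssim\beta$. Hence $\|z^n\|_{L^2}\lesssim\beta\|\sigma^n\|_\infty^{3/2}\lesssim\beta h$.

Interpolate $\sigma$ linearly on $[t_{n-1},t_n]$, and define $z(t)$ by the same formula. The chain rule gives

$$|z_t|\lesssim\beta(1+|\sigma_t|+\sigma|\sigma_{st}|)\lesssim\beta(1+\|\bar\partial e^{n-1}\|_\infty).$$

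At each time the support of $z_t$ has area $O(\mu_n)$. Integrate in $t$ and use Minkowski's inequality. ∎

Let $\varphi$ be continuous, divergence-free, and $C^2$ up to $\Gamma(t_n)$ from either side. Its tangential derivative does not jump. Hence the jump of $\partial_r\varphi$ is tangential, and equals $b(s)\nabla^\perp r$ for a scalar $b$. We say that $\varphi$ has *size* $(\lambda,\lambda')$ if $\lambda\le\lambda'\le\lambda/\varepsilon$ and

$$
\|\varphi\|_{W^{1,\infty}}\le\lambda,\qquad \|\nabla^2\varphi\|_{L^\infty(\Omega\setminus\Gamma)}+\sum_{k=1}^3\varepsilon^{k-1}\|\partial_s^kb\|_\infty\le\lambda' .
$$

Define $\Pi_n\varphi=\Pi(\varphi-Z^nb)$. This field is discretely divergence-free, has the same mean as $\varphi$, and equals $\Pi\varphi$ outside the layer.

For a grid field $\Phi$, let $\gamma_n\Phi$ be the piecewise linear function on $\mathbb S$ with nodal values $(J\Phi)(X_m^{n-1})$.

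**Lemma 3.** *If $\varphi$ has size $(\lambda,\lambda')$ and $\Phi=\Pi_n\varphi$, then $\|\Phi\|_\infty+\|D\Phi\|_\infty\lesssim\lambda$. For $n\ge1$, pointwise in $s$,*

$$
|\gamma_n\Phi-\varphi\circ Y^n|\lesssim\lambda\sigma^n,\qquad
|\partial_s(\gamma_n\Phi-\varphi\circ Y^n)|\lesssim\lambda|e_s^{n-1}|+\lambda'\sigma^n . \tag{10}
$$

*Proof.* Put $\varphi^\flat=\varphi-Z^nb$. By Lemma 2, $\|\varphi^\flat\|_{W^{1,\infty}}\lesssim\lambda$, which gives the bounds on $\Phi$. Also $\varphi^\flat=\varphi$ on the curve.

Let $B_m$ be the ball with centre $Y^n(s_m)$ and radius

$$R_m=C_0h+\max\big(|e^{n-1}(s_m)|,|e^{n-1}(s_{m+1})|\big).$$

Choose $C_0$ so that $B_m$ contains $Y^n([s_m,s_{m+1}])$, the segment $[X^{n-1}_m,X^{n-1}_{m+1}]$, and the stencil of $J\Pi$ about each point of that segment. By (9), $R_m\le\sigma^n$ on $[s_m,s_{m+1}]$. This proves the first estimate in (10).

For $x\in B_m$ we have $|s(x)-s_m|\lesssim h^{2/3}\ll\varepsilon$. So (9) gives $|r(x)|\le R_m\le\sigma^n(s(x))$. Thus on $B_m$

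$$
\varphi^\flat=\varphi-b\,r_+\nabla^\perp r-\tfrac12r_+^2\nabla^\perp b .
$$

The jump in the gradient cancels. Therefore $\varphi^\flat\in C^{1,1}(B_m)$, with $|\nabla^2\varphi^\flat|\lesssim\lambda'$.

Let $G_m=\nabla\varphi^\flat(Y^n(s_m))$. After subtracting its affine Taylor polynomial, $\varphi^\flat$ has Lipschitz constant $O(\lambda'R_m)$ on $B_m$. Since $J\Pi$ reproduces affine functions, (6) gives $\nabla J\Phi=G_m+O(\lambda'R_m)$ near the segment. So on $(s_m,s_{m+1})$,

$$
\partial_s\gamma_n\Phi=G_mX_s^{n-1}+O(\lambda'\sigma^n|X_s^{n-1}|),\qquad
\partial_s(\varphi\circ Y^n)=G_mY_s^n+O(\lambda'\sigma^n).
$$

Subtract, and use $X^{n-1}_s-Y^n_s=e_s^{n-1}+O(\tau)$ together with $\lambda\tau\le\lambda'\sigma^n\le\lambda$. ∎

### Traces on the numerical curve

Hypothesis (H) does not imply that the polygon $X^{n-1}$ is embedded. The next lemma does not need this.

**Lemma 4.** *Every grid field $w$ satisfies*

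$$
|\partial_s\gamma_nw|_0^2\lesssim h^{-2}(h+\mathcal E^{n-1})\|Dw\|_h^2, \tag{11}
$$

$$
\|\gamma_nw-(Iw)\circ Y^n\|_{L^1}\lesssim\mu_n^{1/2}\|Dw\|_h . \tag{12}
$$

*Proof.* Drop the index $n-1$ from $X,e,\mathcal E$, and put $d=\|Dw\|_h$. By (S), $|Y(s,t)-Y(s',t)|\ge2c_0|s-s'|$ for some $c_0>0$, with distances taken in $\Omega$ and $\mathbb S$.

Let $\mathcal G$ be the set where the uncentred Hardy–Littlewood maximal function of $|e_s|$ is at most $c_0$. Then $|\mathbb S\setminus\mathcal G|\lesssim\mathcal E$, and $|X(s)-X(s')|\ge c_0|s-s'|$ for $s,s'\in\mathcal G$. By Fubini's theorem, for $R\ge h$,

$$
\int_{\mathcal G}\big[\omega(X(s),R)^2+\omega(Y^n(s),R)^2\big]\,ds\lesssim R\,d^2 . \tag{$*$}
$$

Also $\omega\le d$ everywhere. Hence

$$
\int_{\mathbb S}\omega(X(s),Ch)^2(1+|e_s|^2)\,ds\lesssim(h+\mathcal E)\,d^2 .
$$

By (6), this bounds both $h^2|\partial_s(Jw\circ X)|_0^2$ and $|(Jw-Iw)\circ X|_0^2$. The function $\gamma_nw$ is the linear interpolant of $Jw\circ X$. We obtain (11), and also $|\gamma_nw-Iw\circ X|_0\lesssim\mu_n^{1/2}d$.

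It remains to compare $Iw$ on the two curves. We have $|X(s)-Y^n(s)|\le\sigma^n(s)$. Poincaré's inequality on dyadic balls gives

$$
|Iw(X(s))-Iw(Y^n(s))|\lesssim\sum_{R=2^kh\le\sigma^n(s),\ k\ge0}\big[\omega(X(s),CR)+\omega(Y^n(s),CR)\big].
$$

By Cauchy–Schwarz, $(*)$ and Chebyshev's inequality, the integral over $\mathcal G$ is at most a constant times

$$
d\sum_RR^{1/2}\,|\{\sigma^n\ge R\}|^{1/2}\lesssim d\sum_RR^{1/2}\min(1,\mu_n/R)\lesssim\mu_n^{1/2}d .
$$

The integral over the complement is $O(\mathcal E|\log h|\,d)$, which is $O(\mu_n^{1/2}d)$ by (H). ∎

## 5. The energy estimate

By (S), $v^n$ has size $(C,C)$, and its jump coefficient $b(s,t)$ is smooth. Define

$$
V^n=\Pi_nv^n,\quad w^n=u^n-V^n,\quad d_n=\|Dw^n\|_h,\quad
\mathcal E^n=\frac\varrho2\|w^n\|_h^2+\int_{\mathbb S}W(X_s^n|Y_s^n)\,ds . \tag{13}
$$

The field $w^n$ has mean zero and is discretely divergence-free. Put

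$$
E_n=h+\max_{k\le n}\mathcal E^k+\tau\sum_{k=0}^nd_k^2 .
$$

Initially $\|e^0\|_\infty\lesssim h^2$ and $|e^0|_1+\|w^0\|_h\lesssim h$. Hence $\mathcal E^0\lesssim h^2$, $d_0\lesssim1$ and $E_0\lesssim h$. By (9),

$$
\mu_n\lesssim E_{n-1}+|e^{n-1}|_0+|e^{n-2}|_0 . \tag{14}
$$

Since $\bar\partial Y^n=v^n\circ Y^n+O(\tau)$ in $C^1$, Lemma 3 gives

$$
\bar\partial e^n=\gamma_nw^n+\zeta^n,\qquad |\zeta^n|\lesssim\sigma^n,\qquad |\zeta_s^n|\lesssim|e_s^{n-1}|+\sigma^n . \tag{15}
$$

By (7), $\|\bar\partial e^n\|_\infty\lesssim1+|\log h|^{1/2}d_n$. As $\mu_n\lesssim h^{2/3}$, the last estimate of Lemma 2 now implies

$$
\|\bar\partial z^n\|_{L^2}\lesssim\beta(\mu_n^{1/2}+h^{1/4}d_{n-1}),\qquad
\|\bar\partial z^n\|_{L^1}+\mu_n^{1/2}\|\bar\partial z^n\|_{L^2}\lesssim\beta(\mu_n+\varepsilon d_{n-1}). \tag{16}
$$

Write $\pi^n=\mathcal T(X_s^n)-\mathcal T(Y_s^n)$ and $\mathcal N^n=\mathcal B(V^n,w^n)+\mathcal B(w^n,V^n)+\mathcal B(w^n,w^n)$.

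**Lemma 5.** *For every mean-zero grid field $\Phi$ with $\operatorname{div}_h\Phi=0$,*

$$
\varrho(\bar\partial w^n,\Phi)_h+(Dw^n,D\Phi)_h+\langle\pi^{n-1},\partial_s\gamma_n\Phi\rangle=\varrho(\mathcal N^{n-1},D\Phi)_h+\mathcal R^n(\Phi), \tag{17}
$$

*where*

$$
|\mathcal R^n(\Phi)|\lesssim(\mu_n^{1/2}+h^{1/4}d_{n-1})\|D\Phi\|_h,\qquad
|\mathcal R^n(\Phi)|\lesssim(\mu_n+\varepsilon d_{n-1})\|D\Phi\|_\infty .
$$

*Proof.* Test (3) with $\Phi$. The spread force contributes

$$-\langle\mathcal T(X_s^{n-1}),\partial_s\gamma_n\Phi\rangle=-\langle\pi^{n-1},\partial_s\gamma_n\Phi\rangle+\langle F^{n-1},\gamma_n\Phi\rangle.$$

Test (1) at time $t_n$ with $I\Phi$, use (4) and (5), and subtract. This gives (17) with

$$
\mathcal R^n(\Phi)=(r_0,\Phi)_h+(r_1,D\Phi)_h+\varrho(\Pi\bar\partial z^n,\Phi)_h+\langle F^{n-1},\gamma_n\Phi\rangle-\langle F^n,I\Phi\circ Y^n\rangle .
$$

Here $z^n$ is the correction in $V^n=\Pi(v^n-z^n)$, and

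$$
\begin{aligned}
r_0&=g_h^n-\Pi g^n+\varrho\,\Pi(v_t^n-\bar\partial v^n),\\
r_1&=M(\nabla v^n-\varrho\,v^n\otimes v^n-q^n\mathrm{Id})-DV^n+\varrho\,\mathcal B(V^{n-1},V^{n-1})+\operatorname{diag}\big((q^n)_i^\sharp\big).
\end{aligned}
$$

All these terms are bounded. Outside $\Sigma_n$ the stencils lie on one side of the curve and the corrections vanish, so the terms cancel to order $h$. The grid mean removed from $g$ is also $O(h)$. Thus $|r_0|+|r_1|\lesssim h+1_{\Sigma_n}$, which is $O(\mu_n^{1/2})$ in $\ell^2$ and $O(\mu_n)$ in $\ell^1$.

The third term of $\mathcal R^n$ is bounded by (16). In the force terms, $F^n-F^{n-1}=O(\tau)$. For the first bound use (12). For the second use the pointwise estimate $|\gamma_n\Phi-I\Phi\circ Y^n|\lesssim\sigma^n\|D\Phi\|_\infty$. Undifferentiated $\Phi$ is controlled by $D\Phi$, because $\Phi$ has mean zero. ∎

**Proposition 6.** *For $n\le n_*$,*

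$$E_n\lesssim h+\tau\sum_{k<n}\big(E_k+|e^k|_0\big).$$

*Proof.* At a fixed $s$, let $P,P'$ be $X_s^{n-1},X_s^n$, and let $Q,Q'$ be $Y_s^{n-1},Y_s^n$. Put $p=P-Q$ and $p'=P'-Q'$. By (W) and Taylor's formula,

$$
\begin{aligned}
W(P')-W(P)&\le\mathcal T(P)\cdot(P'-P)+C|P'-P|^2,\\
W(Q')-W(Q)&=\mathcal T(Q)\cdot(Q'-Q)+O(\tau^2),\\
\mathcal T(Q')-\mathcal T(Q)&=W''(Q)(Q'-Q)+O(\tau^2).
\end{aligned}
$$

Therefore

$$
\begin{aligned}
W(P'|Q')-W(P|Q)\le{}&\pi^{n-1}\cdot(p'-p)+(\pi^{n-1}-W''(Q)p)\cdot(Q'-Q)\\
&+C(\tau^2+\tau^2|p|+|p'-p|^2).
\end{aligned}
$$

By (2), the second term on the right is $O(\tau|p|^2)$. Integrate in $s$, divide by $\tau$, and use (15) and (11). This gives

$$
\bar\partial\!\int W(X_s^n|Y_s^n)\,ds\le\langle\pi^{n-1},\partial_s\gamma_nw^n\rangle+C\mu_n+CC_*\frac\tau h\,d_n^2 .
$$

Add (17) with $\Phi=w^n$. The elastic terms cancel. By (7),

$$
\varrho\|\mathcal N^{n-1}\|_h\lesssim\varrho\|w^{n-1}\|_h(1+d_{n-1})\lesssim\mu_n^{1/2}+h^{1/4}d_{n-1}.
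$$

For small $h$ and $C_*\tau/h$, Young's inequality yields

$$
\bar\partial\mathcal E^n+\tfrac12d_n^2\le\tfrac14d_{n-1}^2+C\mu_n .
$$

Sum in $n$ and use (14). ∎

The energy $E_n$ is quadratic in the error, while $|e^k|_0$ is linear. We must therefore show that $|e^k|_0$ is, on average in time, as small as $E_n$.

## 6. The parabolic smoothing estimate

Fix $a\in(0,\tfrac14]$. Constants and the required smallness of $h$ may now depend on $a$. Put

$$\Theta_n=\mu_n+\varepsilon(d_n+d_{n-1}).$$

### The error equations against continuous test fields

**Lemma 7.** *We have*

$$
\|\bar\partial e^n-\tilde w^n\circ Y^n\|_{L^1}\lesssim\Theta_n+\mu_n^{1/2}d_n . \tag{18}
$$

*Let $\varphi$ have mean zero and size $(\lambda,\varepsilon^{-1+a/4}\lambda)$ at time $t_n$. Put $\iota=0$ if $\varphi\in C^2(\Omega)$, and $\iota=1$ otherwise. Then*

$$
\begin{aligned}
\Big|\varrho(\bar\partial w^n,\Pi_n\varphi)_h&+(\nabla\tilde w^n,\nabla\varphi)-\big\langle e^n,\partial_s\big(\mathbb A^n\partial_s(\varphi\circ Y^n)\big)\big\rangle\Big|\\
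&\lesssim\lambda(\Theta_n+\iota\,\mu_n^{1/2}d_n)+\varrho\|\tilde w^{n-1}\|_{-a}\|\varphi\|_{1+a}.
\end{aligned}\tag{19}
$$

*Proof.* Estimate (18) follows from (15), (12) and (8).

For (19), put $\Phi=\Pi_n\varphi$ in (17), and write $\lambda'=\varepsilon^{-1+a/4}\lambda$. The residual is $O(\lambda\Theta_n)$ by Lemmas 3 and 5.

*Viscous term.* By (4) and $\operatorname{div}\varphi=0$,

$$(Dw^n,D\Phi)_h-(\nabla\tilde w^n,\nabla\varphi)=(Dw^n,D\Phi-M\nabla\varphi)_h.$$

We have $|D\Phi-M\nabla\varphi|\lesssim h\lambda'+\iota\lambda1_{\Sigma_n}$. So this difference is $O(\lambda(\varepsilon+\iota\mu_n^{1/2})d_n)$.

*Convective term.* The quadratic part is $O(\lambda\varrho\|w^{n-1}\|_h^2)=O(\lambda\mu_n)$. After shifting indices, the linear part equals $\varrho(w^{n-1},G_h)_h$, where

$$
|G_h-\Pi G|\lesssim\lambda(\varepsilon+1_{\Sigma_n}),\qquad G=(\nabla\varphi+\nabla\varphi^{\mathsf T})v^n .
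$$

Replacing $G_h$ by $\Pi G$ costs $O(\lambda\mu_n)$. By (8),

$$(w^{n-1},\Pi G)_h=(\tilde w^{n-1},G)+O(\lambda hd_{n-1}).$$

Since $v^n$ is Lipschitz, $\|G\|_{H^a}\lesssim\|\varphi\|_{1+a}$. This gives the last term of (19).

*Elastic term.* By (2) and (10),

$$
\big|\langle\pi^{n-1},\partial_s\gamma_n\Phi\rangle-\langle\mathbb A^ne_s^{n-1},\partial_s(\varphi\circ Y^n)\rangle\big|\lesssim\lambda\mu_n+\lambda'\mu_n(\mathcal E^{n-1})^{1/2}\lesssim\lambda\mu_n .
$$

The last step uses $\lambda'(\mathcal E^{n-1})^{1/2}\le\lambda\,\varepsilon^{a/4}C_*^{1/2}\le\lambda$.

Finally, integrate by parts and replace $e^{n-1}$ by $e^n$. This costs $O(\tau\lambda'\|\bar\partial e^n\|_{L^1})$. It is $O(\lambda\Theta_n)$, because $\tau\lambda'\le\varepsilon\lambda$ and, by (18), $\|\bar\partial e^n\|_{L^1}\lesssim d_n+\Theta_n$. ∎

### The single layer and the filter

For $\psi:\mathbb S\to\mathbb R^2$, let $S(t)\psi$ be the mean-zero divergence-free field satisfying

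$$
(\nabla S\psi,\nabla\varphi)=\langle\psi,\varphi\circ Y\rangle \tag{20}
$$

for all mean-zero divergence-free $\varphi\in H^1$. This is the Stokes single layer potential. Near the origin its kernel is $\frac1{4\pi}(-\log|x|\,\mathrm{Id}+x\otimes x/|x|^2)$ plus a smooth function.

We use the following standard facts, all uniform in $t$.

**(P1)** For $k=0,1$ and $0<\alpha<1$, $S$ maps $C^{k,\alpha}(\mathbb S)$ boundedly into $C^{k+1,\alpha}$ on each side of the curve. This is Miranda's theorem on layer potentials; see [4, Ch. 4]. The field $S\psi$ is continuous, and its jump coefficient is $b=-\psi\cdot\nabla^\perp r/|Y_s|$.

**(P2)** $\|S\psi\|_{1+a}+\|(\partial_tS)\psi\|_a\lesssim|\psi|_0$. This is dual to the trace theorem on $H^{1-a}$ and $H^{2-a}$.

**(P3)** On the curve, the kernel equals $-\frac1{4\pi}\log|2\sin\frac{s-s'}2|\,\mathrm{Id}$ plus a smooth function. So $\psi\mapsto(S\psi)\circ Y$ is, modulo a smoothing operator, the Fourier multiplier $1/(4|l|)$, $l\ne0$. Hence

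$$
\mathcal L\psi=-\partial_s\big(\mathbb A\,\partial_s((S\psi)\circ Y)\big)
$$

is a classical pseudodifferential operator of order 1 with positive definite principal symbol $|l|\mathbb A/4$. Gårding's inequality [13, Ch. II] gives

$$
\langle\eta,\mathcal L\Lambda^{-2a}\eta\rangle\ge c\,|\eta|_{1/2-a}^2-C|\eta|_{-a}^2 . \tag{21}
$$

This is the parabolic smoothing.

Let $\mathsf F$ be the Fourier multiplier $\chi(\varepsilon l/m_0)$ on $\mathbb S$, where $m_0=2\max|Y_s|$. These symbols are bounded in the class $S^0_{1,0}$ uniformly in $\varepsilon$. By the symbol calculus [13, Ch. II], the commutator $[\mathcal L,\mathsf F]$ is uniformly bounded on $H^a$.

By (P1) with $\alpha=a/4$, and the Sobolev and Bernstein inequalities,

$$
S\mathsf F\psi\ \text{ has size }(\lambda,\varepsilon^{-1+a/4}\lambda)\quad\text{with }\lambda=C|\psi|_{1/2+a/2}. \tag{22}
$$

For time-independent $\psi$, the jump coefficient of $S\mathsf F\psi$ satisfies the hypothesis of Lemma 2 with $\beta\lesssim\|\mathsf F\psi\|_\infty$.

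### Low-frequency unknowns

Let $y^n$ be the Fourier projection of $\tilde w^n$ onto frequencies $|\xi|\le1/\varepsilon$. Define a trigonometric polynomial $\eta^n$ by

$$
\langle\eta^n,\psi\rangle=\langle e^n,\mathsf F\psi\rangle+\varrho\,(w^n,\Pi_nS^n\mathsf F\psi)_h\qquad\text{for all }\psi .
$$

Thus $\eta^n$ is the filtered position error, corrected for fluid inertia. Set

$$
L_n=|\eta^n|_{-a}^2+\varrho\|y^n\|_{-1-a}^2,\qquad
N_n^2=\max_{k\le n}L_k+\tau\sum_{k=0}^n\big(|\eta^k|_{1/2-a}^2+\|y^k\|_{-a}^2\big).
$$

The discarded frequencies are controlled by the energy. Since $\varepsilon(\mathcal E^n)^{1/2}\le E_n$,

$$
|e^n-\mathsf Fe^n|_0+\varrho\|\tilde w^n-y^n\|_{-1}\lesssim E_n,\qquad \|\tilde w^n-y^n\|_0\lesssim\varepsilon d_n . \tag{23}
$$

We also have

$$
|\eta^n-\mathsf Fe^n|_{1/2-a}\lesssim\varrho\|y^n\|_{-1-a}+E_n . \tag{24}
$$

To see this, write $\Pi_nS^n\mathsf F\psi=\Pi(S^n\mathsf F\psi-z^n)$. By (20),

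$$
\langle\eta^n-\mathsf Fe^n,\psi\rangle=\varrho\big\langle((-\Delta)^{-1}\tilde w^n)\circ Y^n,\mathsf F\psi\big\rangle-\varrho(w^n,\Pi z^n)_h .
$$

By the trace theorem, the first term is $O(\varrho\|\tilde w^n\|_{-1-a}|\psi|_{a-1/2})$. By Lemma 2 and Bernstein's inequality, the second is at most a constant times

$$(\mathcal E^n)^{1/2}h\|\mathsf F\psi\|_\infty\lesssim(\mathcal E^n)^{1/2}\varepsilon|\psi|_{-1/2}\le E_n|\psi|_{a-1/2}.$$

Together with (23), this proves (24). In particular,

$$
|e^n|_{-a}\lesssim L_n^{1/2}+E_n,\qquad |e^n|_0\lesssim|\eta^n|_0+L_n^{1/2}+E_n,\qquad N_0\lesssim h . \tag{25}
$$

**Proposition 8.** *For $n\le n_*$, $\;N_n\lesssim E_n$.*

*Proof.* **Step 1: the equation for $\eta$.** Fix $\psi$, and put $\Phi^k=\Pi_kS^k\mathsf F\psi$. Then

$$
\langle\bar\partial\eta^k,\psi\rangle=\langle\bar\partial e^k,\mathsf F\psi\rangle+\varrho(\bar\partial w^k,\Phi^k)_h+\varrho(w^{k-1},\bar\partial\Phi^k)_h .
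$$

The last term equals

$$\varrho(\tilde w^{k-1},(\bar\partial S^k)\mathsf F\psi)-\varrho(w^{k-1},\Pi\bar\partial z^k)_h.$$

We bound it by (P2) and (16), using $\varrho\|w^{k-1}\|_h\lesssim\mu_k^{1/2}$.

In the first term, (18) lets us replace $\bar\partial e^k$ by $\tilde w^k\circ Y^k$. By (20), that term then becomes $(\nabla\tilde w^k,\nabla S^k\mathsf F\psi)$. Now (19) and (22) give

$$
\big|\langle\bar\partial\eta^k,\psi\rangle+\langle e^k,\mathcal L^k\mathsf F\psi\rangle\big|\lesssim|\psi|_{1/2+a/2}(\Theta_k+\mu_k^{1/2}d_k)+\|\tilde w^{k-1}\|_{-a}|\psi|_0 .
$$

Split the elastic term as

$$
\langle e,\mathcal L\mathsf F\psi\rangle=\langle\eta,\mathcal L\psi\rangle+\langle\mathsf Fe-\eta,\mathcal L\psi\rangle+\langle e,[\mathcal L,\mathsf F]\psi\rangle .
$$

Take $\psi=\Lambda^{-2a}\eta^k$. Use (21), (24), (25), the commutator bound and Young's inequality. For some $c>0$,

$$
\begin{aligned}
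\bar\partial|\eta^k|_{-a}^2+c\,|\eta^k|_{1/2-a}^2\lesssim{}&L_k+E_k^2+\Theta_k^2+\|\tilde w^{k-1}\|_{-a}L_k^{1/2}\\
&+|\eta^k|_{1/2-3a/2}\,\mu_k^{1/2}d_k .
\end{aligned}\tag{26}
$$

**Step 2: the equation for $y$.** Take $\varphi=(-\Delta)^{-1-a}y^k$ in (19). By the Sobolev and Bernstein inequalities, this field has the required size with $\lambda=C\|\varphi\|_{2+a}=C\|y^k\|_{-a}$. It is smooth, so $\iota=0$ and $(\bar\partial w^k,\Pi_k\varphi)_h=(\bar\partial y^k,\varphi)$.

Let $f=\partial_s(\mathbb A^k\partial_s(\varphi\circ Y^k))$. The trace theorem gives $|f|_{a-1/2}\lesssim\lambda$.

We also claim that $|(1-\mathsf F)f|_0\lesssim\lambda$. Suppose $|\xi|\le1/\varepsilon$ and $|l|\ge m_0/\varepsilon$. The phase $\xi\cdot Y^k(s)-ls$ has derivative at least $|l|/2$ in modulus, and its higher derivatives are $O(|l|)$. Integrate by parts ten times and sum over the $O(\varepsilon^{-2})$ modes of $\varphi$. This gives $|\hat f(l)|\lesssim\varepsilon^{-4}|l|^{-10}\|\varphi\|_0$, which proves the claim.

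Hence $|\langle e^k,f\rangle|\lesssim\lambda(|\mathsf Fe^k|_{1/2-a}+|e^k|_0)$. With (24) and (25), we obtain

$$
\varrho\,\bar\partial\|y^k\|_{-1-a}^2+\|y^k\|_{-a}^2\lesssim|\eta^k|_{1/2-a}^2+L_k+E_k^2+\Theta_k^2+\|\tilde w^{k-1}\|_{-a}L_k^{1/2}. \tag{27}
$$

**Step 3: summation.** Add a small multiple of (27) to (26), and sum in time. With $R_n=E_n^2+\tau\sum_{k\le n}L_k$, this gives

$$
N_n^2\lesssim R_n+\tau\sum_{k=1}^n\Big(\Theta_k^2+\|\tilde w^{k-1}\|_{-a}L_k^{1/2}+|\eta^k|_{1/2-3a/2}\,\mu_k^{1/2}d_k\Big). \tag{28}
$$

We show that each of the three sums is at most $\theta N_n^2+C_\theta R_n$, for any $\theta>0$.

For the first sum, $\varepsilon^2\tau\sum d_k^2\le hE_n\le E_n^2$. The terms $\mu_k^2$ are handled by (14), (25) and the interpolation inequality

$$|\eta|_0\le\theta|\eta|_{1/2-a}+C_\theta|\eta|_{-a}. \tag{29}$$

For the second sum, (23) gives $\tau\sum\|\tilde w^k\|_{-a}^2\lesssim N_n^2+E_n^2$. Apply Cauchy–Schwarz and Young's inequality.

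For the third sum, use

$$
|\eta|_{1/2-3a/2}\le|\eta|_{1/2-a}^{1-a}|\eta|_{-a}^a,\qquad |\eta|_0\le|\eta|_{1/2-a}^{2a}|\eta|_{-a}^{1-2a}.
$$

Take $\ell^p$ norms in $k$ with weight $\tau$. The first inequality bounds $|\eta^k|_{1/2-3a/2}$ in $\ell^{2/(1-a)}$ by $N_n$. The second, with (14) and (25), bounds $\mu_k$ in $\ell^{1/a}$ by $C(N_n+E_n)$. Since $\frac{1-a}2+\frac a2+\frac12=1$, Hölder's inequality bounds the third sum by

$$
CN_n(N_n+E_n)^{1/2}E_n^{1/2}\le\theta N_n^2+C_\theta E_n^2 .
$$

For small $\theta$, (28) becomes $N_n^2\lesssim E_n^2+\tau\sum_{k\le n}N_k^2$. The sequence $E_n$ is nondecreasing and $\tau$ is small, so the discrete Gronwall inequality finishes the proof. ∎

## 7. Proof of Theorem 1

First take $a=\frac14$. By (25), (29) and Proposition 8, for every $\theta>0$,

$$
\tau\sum_{k<n}|e^k|_0\le\theta E_n+C_\theta\,\tau\sum_{k<n}E_k .
$$

Insert this in Proposition 6 with $\theta$ small. We get $E_n\lesssim h+\tau\sum_{k<n}E_k$. Gronwall's inequality gives

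$$
E_n\le C_\sharp h\qquad(n\le n_*),
$$

where $C_\sharp\ge1$ does not depend on $C_*$ or $n_*$. Choose $C_*=C_\sharp$, and then choose $c_*$ and $h_0$ small enough for all the preceding estimates. The first bound in (H) then holds at $k=n_*$.

By (23), (25) and Proposition 8,

$$
|e^n|_0\lesssim\varepsilon^{-a}|e^n|_{-a}+E_n\lesssim h^{1-a/2},\qquad
\|e^n\|_\infty\lesssim|e^n|_0^{1/2}|e^n|_1^{1/2}\lesssim h^{3/4-a/4}. \tag{30}
$$

For $a=\frac14$ the last exponent is $\frac{11}{16}>\frac23$. After decreasing $h_0$, the second bound in (H) also holds at $k=n_*$. Both bounds hold at $k=0$. By induction they hold for all $t_n\le T$, and $E_n\lesssim h$ throughout.

Estimate (b) follows from (25) and $N_n\lesssim h$.

For (a), write $u^n-v^n=w^n+(V^n-v^n)$. By Lemmas 2 and 3, $\|V^n-v^n\|_h\lesssim h$, and $|D(V^n-v^n)|\lesssim h+1_{\Sigma_n}$ for $n\ge1$. By (14) and (b), $\tau\sum\mu_n\lesssim h$. The term $n=0$ contributes $O(\tau)$ to the sum in (a). Together with $E_n\lesssim h$ and (30), this proves (a).

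For (c), apply Proposition 8 with an arbitrary $a\in(0,\frac14]$. This requires $h$ to be small depending on $a$, but imposes no new condition on $\tau/h$. The position estimates are (30). By (6), (8) and (23),

$$
\|w^n\|_h\lesssim\|y^n\|_0+\varepsilon d_n\le\varepsilon^{-a}\|y^n\|_{-a}+\varepsilon d_n .
$$

Hence $(\tau\sum\|u^n-v^n\|_h^2)^{1/2}\lesssim h^{1-a/2}$. Choose $a\le2\delta$. For the remaining values of $h\le h_0$, which are bounded below, (c) follows from $E_n\lesssim h$, (7) and (a) by enlarging $C_\delta$. ∎
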